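\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mH}{\mathcal{H}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Singular sheets of minimizing maps]{On Crossings of Singular Sheets of Energy Minimizing Maps into $\Sp^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two codimension-three sheets of the singular set of an energy minimizing map into $\Sp^2$ can neither cross nor touch, whatever the dimension of the domain. The main tool is a stability inequality for test functions with a pole along the singular set. Transversal crossings, which first become possible in dimension six, are exactly the borderline case of this inequality. They are excluded because $\R^3$ carries no norm-preserving bilinear product. For maps into $\Sp^3$, transversal crossings do occur.
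\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge3$. A map $u\in W^{1,2}_{\mathrm{loc}}(\Omega,\Sp^2)$ is called \textit{minimizing} if
\[
\int_D|\nabla u|^2\le\int_D|\nabla v|^2
\]
whenever $D\Subset\Omega$ and $v\in W^{1,2}_{\mathrm{loc}}(\Omega,\Sp^2)$ agrees with $u$ outside $D$. By Schoen--Uhlenbeck \cite{SU82}, such a map is smooth away from a closed set $\sing u$ of dimension at most $n-3$.

For $n=3$, Brezis--Coron--Lieb \cite{BCL86} showed that every singularity is modeled on $x/|x|$, and Almgren--Lieb \cite{AL88} showed that singular points keep a definite distance from one another. For $n=4$, Hardt--Lin \cite{HL90} proved that $\sing u$ is locally the union of a finite set and finitely many H\"older continuous curves with finitely many crossings. Their theorem does not decide whether crossings occur. We refer to \cite{Har97} for a survey. Smooth harmonic maps $\Sp^3\to\Sp^2$, which model isolated singularities in dimension four, have been studied by Coron--Gulliver \cite{CG89}, Rivi\`ere \cite{Riv19} and, recently, Gianocca--Guerra--Ziener \cite{GGZ26}.

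In higher dimensions, $\sing u$ is $(n-3)$-rectifiable with locally finite measure by Simon \cite{Sim95} and Naber--Valtorta \cite{NV17}. Mi\'skiewicz \cite{Mis18} proved that its top stratum is a H\"older submanifold of dimension $n-3$. These results describe the singular set away from a subset of lower dimension, and they allow two sheets to cross along that subset. Moreover, the question of crossings does not reduce to dimension four. Two submanifolds of codimension three in general position meet in dimension $n-6$, so the model for a generic crossing is a pair of $3$-planes in $\R^6$.

Our goal is to show that sheets do not cross in any dimension.

\subsection{Non-crossing theorem}

Let $\varepsilon>0$. We call $\Gamma\subset\Omega$ an \textit{$\varepsilon$-flat sheet through} $x_0\in\Gamma$ if there is a ball $B_{2r_0}(x_0)\subset\Omega$ in which $\Gamma$ is closed, and for all $x\in\Gamma\cap B_{r_0}(x_0)$ and $0<r<r_0$ there is an affine $(n-3)$-plane $P$ containing $x$ with
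\[
d_{\mH}\big(\Gamma\cap B_r(x),P\cap B_r(x)\big)\le\varepsilon r .
\]
Here $d_{\mH}$ is the Hausdorff distance. This is Reifenberg's condition. It holds for every $\varepsilon$ at each point of an embedded $C^1$ submanifold of dimension $n-3$.

\begin{theorem}[Non-crossing Theorem]\label{thm:main}
For each $n\ge3$ there is $\varepsilon=\varepsilon(n)>0$ with the following property. Suppose $u:\Omega\to\Sp^2$ is minimizing and $\Gamma_1,\Gamma_2\subset\sing u$ are $\varepsilon$-flat sheets through the same point $x_0$. Then $\Gamma_1=\Gamma_2$ in a neighborhood of $x_0$.
\end{theorem}

Nothing is assumed about the rest of the singular set. Applying the theorem to the local branches of an immersion gives the following.

\begin{corollary}
If the image of a proper $C^1$ immersion of an $(n-3)$-manifold in $\Omega$ is contained in $\sing u$, then this image is an embedded submanifold.
\end{corollary}

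We deduce Theorem \ref{thm:main} from a statement about entire maps.

\begin{theorem}\label{thm:planes}
The singular set of a minimizing map $u:\R^n\to\Sp^2$ contains at most one affine $(n-3)$-plane.
\end{theorem}

\begin{remark}
We do not classify the tangent maps for $n\ge5$. In particular, our results do not exclude points where $\sing u$ is asymptotic to a curved cone.
\end{remark}

\subsection{A stability inequality with poles}

For maps into $\Sp^k$, the second variation gives $(k-2)\int|\nabla u|^2f^2\le k\int|\nabla f|^2$, see \cite{SU84}. When $k=2$ this only says that $\int|\nabla f|^2\ge0$. We show that the same inequality holds for the finite part of the integral when $f$ has a pole along the singular set, and in this form it is a real restriction.

Let $U\subset\Omega$ be open. A \textit{planar set} in $U$ is a relatively closed set $\Gamma\subset U$ which agrees with an affine $(n-3)$-plane near each of its points. Write $\rho=\dist(\cdot,\Gamma)$. We call $f$ \textit{admissible} if $f=h/\rho$, where $h\ge0$ is Lipschitz with compact support in $U$, and we set
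\begin{equation}\label{eq:q}
q(f)=\lim_{\sigma\to0}\left(\int_{\{\rho>\sigma\}}|\nabla f|^2-\frac1\sigma\int_{\{\rho=\sigma\}}f^2\right).
\end{equation}

\begin{theorem}[Stability Inequality]\label{thm:stab}
Suppose $u:\Omega\to\Sp^2$ is minimizing, $\Gamma\subset\sing u$ is a planar set in $U$, and $f$ is admissible. Then $q(f)\ge0$. Moreover,
\begin{equation}\label{eq:stab}
\left(\int du(\nabla f)\cdot\xi\right)^2\le\frac12\,q(f)\int|\nabla\xi|^2
\end{equation}
for every $\xi\in C_c^\infty(\Omega\setminus\sing u,\R^3)$ with $\xi\cdot u=0$.
\end{theorem}

The form $q$ depends on $\Gamma$ but not on $u$. For $n=3$ it is the quadratic form of the Laplacian with resonant point interactions \cite{AGHH88}. It is classical in that theory that two such centers produce a bound state. In our setting this gives an explicit version of the separation theorem of \cite{AL88}.

\begin{corollary}\label{cor:sep}
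Let $u:B_1\subset\R^3\to\Sp^2$ be minimizing. If $0$ and $p\ne0$ are singular points, then $|p|^{-1}-1\le(1-|p|^2)^{-1/2}$. In particular, $|p|>0.46$.
\end{corollary}

\subsection{Idea of the proof}

We compare $u$ with the maps $(u+fa)/|u+fa|$, where $a\in\R^3$. If $u=x/|x|$ and $f=1/|x|$, these are the translates of $u$. Thus a pole of $f$ moves the singular set, which bounded test fields cannot do. A direct expansion of the energy in $a$ would require a rate of convergence of $u$ to its tangent maps. We avoid this by averaging over $a$, in the manner of Hardt--Kinderlehrer--Lin \cite{HKL88}; see also \cite{CG89}. For the weight $|a|^{-5}$, the resulting inequality needs only a lower bound for the energy near $\Gamma$, and the degree provides a sharp one.

By blow-down and dimension reduction, Theorem \ref{thm:planes} reduces to two parallel planes, and to two planes meeting only at the origin of $\R^4$, $\R^5$ or $\R^6$. In $\R^4$, a single singular line already determines the tangent map. For parallel planes and in $\R^5$, we construct $f$ with $q(f)<0$.

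\subsection{Critical case}

For two orthogonal $3$-planes in $\R^6$ the form $q$ is nonnegative, but it has a null sequence. Inequality \eqref{eq:stab} then forces the tangent map to come from a bilinear map $b:\R^3\times\R^3\to\R^3$ with $|b(x,y)|=|x||y|$, and there is no such map. The following elementary example shows that this last obstruction is essential.

\begin{proposition}\label{prop:example}
Let $k=3$ or $7$, and identify $\R^{k+1}$ with the quaternions or the octonions. Then $u(x,y)=xy/(|x||y|)$ is a minimizing map $\R^{2k+2}\to\Sp^k$ whose singular set is the union of two orthogonal $(k+1)$-planes.
\end{proposition}

For $k=3$ these planes have codimension four, the smallest possible by \cite{SU84}. So the analogue of Theorem \ref{thm:main} for $\Sp^3$ is false.

\medskip
Section \ref{sec:notation} fixes notation and recalls the standard theory. In Section \ref{sec:average} we compute the averaged energy and prove Theorem \ref{thm:stab} when no other singular points accumulate on $\Gamma$. In Section \ref{sec:tangent} we remove this restriction and reduce Theorems \ref{thm:main} and \ref{thm:planes} to the critical case, which is treated in Section \ref{sec:critical}.

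\section{Notation and definitions}\label{sec:notation}

We write $\Pi(w)=w/|w|$ for $w\in\R^3\setminus\{0\}$, and $\fint$ for an average. For a minimizing map $u$, let
\[
\Theta_u(x,r)=r^{2-n}\int_{B_r(x)}|\nabla u|^2 .
\]
\textit{Homogeneous} always means homogeneous of degree zero. A \textit{hedgehog} with axis a linear $(n-3)$-plane $P$ is a map of the form $y+z\mapsto Oz/|z|$, where $y\in P$, $z\in P^\perp$ and $O:P^\perp\to\R^3$ is a linear isometry. All hedgehogs on $\R^n$ have the same density $\Theta_0$ at the origin. We call $x$ a \textit{hedgehog point} of $u$ if some tangent map of $u$ at $x$ is a hedgehog.

We use the following facts. For the first four, see \cite{SU82,Luc88,Sim96}. The last one is due to \cite{BCL86}.

\begin{enumerate}
\item[(F1)] $\Theta_u(x,r)$ is nondecreasing in $r$, and it is constant only if $u$ is homogeneous about $x$.
\item[(F2)] A sequence of minimizing maps with locally bounded energy has a subsequence converging strongly in $W^{1,2}_{\mathrm{loc}}$ to a minimizing map. The convergence is locally smooth off the singular set of the limit. In particular, limits of singular points are singular.
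\item[(F3)] Tangent maps are homogeneous and minimizing. A tangent map of a homogeneous minimizing map at $x\neq0$ is invariant under translations along $\R x$. A minimizing map invariant along a subspace $V$ restricts to a minimizing map on $V^\perp$.
\item[(F4)] Let $\mathcal S^j$ be the set of singular points at which no tangent map is invariant along a subspace of dimension $j+1$. Then $\dim\mathcal S^j\le j$ for $j\ge0$, $\mathcal S^j=\emptyset$ for $j<0$, and $\sing u=\mathcal S^{n-3}$.
\item[(F5)] A nonconstant homogeneous minimizing map which is invariant along an $(n-3)$-plane is a hedgehog.
\end{enumerate}
In particular, $\mH^{n-3}$-almost every singular point is a hedgehog point.

Let $\Gamma$ be a planar set and let $f=h/\rho$ be admissible. For small $\delta$, the points of the tube $\{\rho\le\delta\}$ near $\spt h$ can be written uniquely as $y+z$, with $y\in\Gamma$ and $z$ normal to $\Gamma$, $|z|=\rho$. The function $1/\rho$ is harmonic there, so
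\[
|\nabla f|^2=\rho^{-2}|\nabla h|^2+\operatorname{div}\big(h^2\rho^{-1}\nabla\rho^{-1}\big).
\]
Hence the limit \eqref{eq:q} exists, and
\begin{equation}\label{eq:q2}
q(f)=\int_{\{\rho>\delta\}}|\nabla f|^2+\int_{\{\rho<\delta\}}\frac{|\nabla h|^2}{\rho^2}-\frac1\delta\int_{\{\rho=\delta\}}f^2 .
\end{equation}

Suppose in addition that $\Gamma\subset\sing u$. We call $y\in\Gamma$ \textit{clean} if, in some ball centered at $y$, we have $\sing u=\Gamma$ and $u$ has degree $\pm1$ on the $2$-spheres centered on $\Gamma$ and normal to it. The clean points form an open subset of $\Gamma$.

\section{Averaged energy of the comparison maps}\label{sec:average}

The purpose of this section is the following special case of Theorem \ref{thm:stab}.

\begin{proposition}\label{prop:clean}
Theorem \ref{thm:stab} holds if every point of $\Gamma$ is clean.
\end{proposition}

For $\tau>0$, $\tau\ne1$, define
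\[
\ell(\tau)=\frac1{2\tau}\log\frac{1+\tau}{|1-\tau|},\qquad
\beta=\frac{(1+\tau^2)\ell-1}{2},\qquad
\alpha=\tau^2\ell-\frac\beta2 .
\]

\begin{lemma}\label{lem:average}
Let $u$ be minimizing. Let $f\ge0$ be locally Lipschitz on $\Omega\setminus\sing u$ and vanish outside a compact subset of $\Omega$. Put $v_a=\Pi(u+fa)$.
\begin{enumerate}
\item[(a)] At almost every point of $\{f>0\}$, and for every $t>0$ with $\tau:=1/(tf)\ne1$,
\begin{equation}\label{eq:average}
\fint_{|a|=t}|\nabla v_a|^2=\alpha(\tau)|\nabla u|^2+\beta(\tau)\frac{|\nabla f|^2}{f^2}.
\end{equation}
Almost everywhere on $\{f=0\}$ we have $\nabla v_a=\nabla u$.
\item[(b)] For almost every $a\in\R^3$, if the pointwise gradient of $v_a$ is locally square integrable, then $v_a\in W^{1,2}_{\mathrm{loc}}(\Omega,\Sp^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The last assertion holds because $\nabla f=0$ almost everywhere on $\{f=0\}$. On $\{f>0\}$ we have $v_a=\Pi(w)$, where $w=\tau u+\omega$ and $\omega=a/t\in\Sp^2$. Thus
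\[
|\partial_iv_a|^2=\frac{|\partial_iw|^2-(\partial_iw\cdot v_a)^2}{|w|^2},\qquad \partial_iw=(\partial_i\tau)u+\tau\partial_iu .
\]
Let $\vartheta$ be the angle between $w$ and $u$. When we average over rotations of $\omega$ about $u$, the cross terms cancel and $(\partial_iu\cdot v_a)^2$ becomes $\frac12|\partial_iu|^2\sin^2\vartheta$. So $|\nabla v_a|^2$ becomes
\[
|w|^{-2}\Big(\sin^2\vartheta\,|\nabla\tau|^2+\tau^2\big(1-\tfrac12\sin^2\vartheta\big)|\nabla u|^2\Big).
\]
The variable $s=\omega\cdot u$ is uniformly distributed on $[-1,1]$, and
\[
|w|^2=1+\tau^2+2\tau s,\qquad \sin^2\vartheta=(1-s^2)|w|^{-2}.
\]
Hence the mean of $|w|^{-2}$ is $\ell$. An integration by parts shows that the mean of $|w|^{-2}\sin^2\vartheta$ is
\[
\frac12\int_{-1}^1\frac{1-s^2}{|w|^4}\,ds=-\frac1{2\tau}\int_{-1}^1\frac{s}{|w|^2}\,ds=\frac{\beta}{\tau^2}.
\]
Since $|\nabla\tau|/\tau=|\nabla f|/f$, this proves \eqref{eq:average}.

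(b) The map $u/f$ is locally Lipschitz on $\{f>0\}\setminus\sing u$. By the coarea formula, the set $\{u+fa=0\}$ has $\sigma$-finite $\mH^{n-3}$-measure for almost every $a$. Then $v_a$ is bounded, and locally Lipschitz outside a closed $\mH^{n-1}$-null set. Almost every line parallel to a coordinate axis misses this set, and the claim follows.
\end{proof}

We need some properties of $\alpha$, $\beta$ and of the functions
\[
A(s)=\int_0^s(1-\alpha)\,\tau\,d\tau,\qquad B(s)=\int_0^s\beta\,\tau\,d\tau .
\]

\begin{lemma}\label{lem:AB}
The functions $1-\alpha$ and $\beta>0$ are integrable on $(0,\infty)$, and
\begin{equation}\label{eq:balance}
\int_0^\infty\frac{B(s)-2A(s)}{s^2}\,ds=\int_0^\infty\big(\beta-2(1-\alpha)\big)\,d\tau=0 .
\end{equation}
Moreover, there is an absolute constant $C$ such that
\begin{equation}\label{eq:AB}
0\le A(s)\le\min\{C,s^2/2\},\qquad \big|B(s)-\tfrac23\log^+s\big|\le C .
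\end{equation}
\end{lemma}

\begin{proof}
For $0<\tau<1$ we have $\ell(\tau)=\sum_{j\ge0}\tau^{2j}/(2j+1)$ and $\ell(1/\tau)=\tau^2\ell(\tau)$. Therefore
\begin{gather*}
\alpha(\tau)=\sum_{j\ge1}\frac{j+1}{4j^2-1}\tau^{2j},\qquad
\alpha(1/\tau)=1+\sum_{j\ge2}\frac{j-1}{4j^2-1}\tau^{2j},\\
\beta(\tau)=\beta(1/\tau)=\sum_{j\ge1}\frac{2j}{4j^2-1}\tau^{2j}.
\end{gather*}
The singularities at $\tau=1$ are logarithmic. This gives the integrability, the estimate for $B$, and the upper bounds for $A$.

The first equality in \eqref{eq:balance} is Fubini's theorem. For the second, note that $\beta-2(1-\alpha)=2(\tau^2\ell-1)$. Since $\sum_{j\ge1}(4j^2-1)^{-1}=\frac12$, termwise integration gives
\[
\int_0^1(\tau^2\ell-1)\,d\tau=-\frac12,\qquad \int_1^\infty(\tau^2\ell-1)\,d\tau=\frac12 .
\]
In the same way,
\[
A(\infty)=\frac12-\frac12\sum_{j\ge1}\frac1{4j^2-1}-\frac12\sum_{j\ge2}\frac1{4j^2-1}=\frac16 .
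\]
The function $\alpha$ increases from $0$ on $(0,1)$ and exceeds $1$ on $(1,\infty)$. So $A$ first increases from $0$ and then decreases to $\frac16$. Hence $A\ge0$.
\end{proof}

A first consequence is the interior energy bound of \cite{HKL88}, in a form we shall use for compactness.

\begin{lemma}\label{lem:bound}
If $u$ is minimizing, then $\int|\nabla u|^2\varphi^2\le8\int|\nabla\varphi|^2$ for all $\varphi\in C^\infty_c(\Omega)$.
\end{lemma}

\begin{proof}
Take $f=\varphi^2$, and integrate \eqref{eq:average} against $t^{-2}dt$ over $(1/T,T)$. Lemma \ref{lem:average} and minimality give
\[
\int_{\{f>0\}}\varphi^2|\nabla u|^2\int_{1/(Tf)}^{T/f}(1-\alpha)\,d\tau\le4\int|\nabla\varphi|^2\int_0^\infty\beta\,d\tau .
\]
Let $T\to\infty$ and use \eqref{eq:balance}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clean}]
\textit{Step 1: reduction.} Fix a smooth $\lambda:[0,\infty)\to[0,1]$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Replace $h(y+z)$ by $h(y+\lambda(|z|/\sigma)z)$. These functions are uniformly Lipschitz, and they differ from $h$ only in a bounded part of $\{\rho<2\sigma\}$, where $\int\rho^{-2}=O(\sigma)$. By \eqref{eq:q2}, the value of $q$ changes by $O(\sigma)$. For small $\sigma$, $f$ is unchanged near $\spt\xi$. So we may assume that
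\[
f(y+z)=\frac{c(y)}{|z|}\quad\text{on }\{\rho\le\delta\}
\]
for some $\delta>0$ and some compactly supported Lipschitz function $c\ge0$ on $\Gamma$. All points of $\spt c$ are clean. After decreasing $\delta$, the degree gives
\begin{equation}\label{eq:degree}
\int_{\{|z|=r\}}|\nabla u|^2(y+z)\,d\mH^2(z)\ge8\pi\qquad\text{for }y\in\spt c,\ 0<r<\delta .
\end{equation}

Let $E$ denote the Dirichlet integral over an open set $D\Subset\Omega$ containing the supports of $h$ and $\xi$. Put
\[
v_a=\Pi(u+fa),\qquad w_a=\Pi\big(u+fa+(a\cdot u)\xi\big).
\]
Choose a neighborhood $D'\Subset D\setminus\sing u$ of $\spt\xi$, and $t_0>0$ with $t_0(f+|\xi|)\le\frac12$ on $D'$. Let $0<\epsilon<t_0$ and $L=\log(t_0/\epsilon)$. Below, $C$ denotes constants independent of $\epsilon$.

\smallskip
\textit{Step 2: the energy of $v_a$.} By \eqref{eq:average} and the substitution $\tau=1/(tf)$,
\begin{align*}
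I:={}&\int_\epsilon^{t_0}\fint_{|a|=t}\big(E(v_a)-E(u)\big)\frac{dt}{t^3}\\
={}&\int_{\{f>0\}}\Big[B\Big(\frac1{\epsilon f}\Big)-B\Big(\frac1{t_0f}\Big)\Big]|\nabla f|^2
-\int_{\{f>0\}}\Big[A\Big(\frac1{\epsilon f}\Big)-A\Big(\frac1{t_0f}\Big)\Big]f^2|\nabla u|^2 .
\end{align*}
By \eqref{eq:AB}, the first bracket is at most $\frac23L+C$. It is also at most $B(1/(\epsilon f))$. In the tube we have $|\nabla f|^2=c^2\rho^{-4}+|\nabla c|^2\rho^{-2}$. We use the second bound for the term $c^2\rho^{-4}$, and the first bound for everything else.

In the second integral, $A(1/(t_0f))f^2\le1/(2t_0^2)$, so this term contributes at most $C$. Since $A\ge0$, we may discard the term containing $A(1/(\epsilon f))$ outside the tube, and apply \eqref{eq:degree} to it inside. Altogether,
\begin{align*}
I\le{}&\frac23L\left(\int_{\{\rho>\delta\}}|\nabla f|^2+\int_{\{\rho<\delta\}}\frac{|\nabla c|^2}{\rho^2}\right)\\
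&+4\pi\int_{\{c>0\}}c^2\int_0^\delta(B-2A)\Big(\frac r{\epsilon c}\Big)\frac{dr}{r^2}\,d\mH^{n-3}+C .
\end{align*}
By \eqref{eq:balance}, \eqref{eq:AB} and the boundedness of $c$,
\[
\int_0^\delta(B-2A)\Big(\frac r{\epsilon c}\Big)\frac{dr}{r^2}
=-\int_\delta^\infty(B-2A)\Big(\frac r{\epsilon c}\Big)\frac{dr}{r^2}\le-\frac{2L}{3\delta}+C .
\]
Since $4\pi\int_\Gamma c^2=\int_{\{\rho=\delta\}}f^2$, comparison with \eqref{eq:q2} yields
\begin{equation}\label{eq:step2}
I\le\tfrac23\,L\,q(f)+C .
\end{equation}
In particular, $E(v_a)<\infty$ for almost every $a$ with $\epsilon<|a|<t_0$. By Lemma \ref{lem:average}(b), $v_a$ is a competitor for $u$ for almost every such $a$. The same is true of $w_a$, because $w_a-v_a$ is Lipschitz with compact support in $D'$.

\smallskip
\textit{Step 3: the effect of $\xi$.} For a small Lipschitz field $X$ on $D'$, write $X^\top=X-(X\cdot u)u$. Then
\[
\Pi(u+X)=u+(1-X\cdot u)X^\top-\tfrac12|X^\top|^2u+O(|X|^3),
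\]
and, up to an error $O(\|X\|_{W^{1,\infty}}^3)$,
\[
|\nabla\Pi(u+X)|^2=|\nabla u|^2+2\nabla u\cdot\nabla\big((1-X\cdot u)X^\top\big)+|\nabla X^\top|^2-|\nabla u|^2|X^\top|^2 .
\]
We apply this to $X=fa+(a\cdot u)\xi$ and to $X=fa$, and subtract. The two fields $(1-X\cdot u)X^\top$ differ by a tangent field with compact support in $D'$. This difference contributes nothing after integration, since $u$ is harmonic. Set
\[
Q(X,Y)=\int_{D'}\nabla X\cdot\nabla Y-|\nabla u|^2X\cdot Y,\qquad K_j=e_j-u^ju\quad(j=1,2,3).
\]
We obtain
\[
\fint_{|a|=t}\big(E(w_a)-E(v_a)\big)=\frac{t^2}3\sum_{j}\Big(2Q(fK_j,u^j\xi)+Q(u^j\xi,u^j\xi)\Big)+O(t^3).
\]
From $|u|=1$ we get $\sum_jQ(u^j\xi,u^j\xi)=\int|\nabla\xi|^2$. Next we use the identities $\sum_ju^jK_j=0$, $\partial_iK_j=-(\partial_iu^j)u-u^j\partial_iu$ and $\Delta u\cdot\xi=0$. They give
\[
\sum_jQ(fK_j,u^j\xi)=\int du(\nabla f)\cdot\xi-f\,\nabla u\cdot\nabla\xi=2\int du(\nabla f)\cdot\xi .
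\]

Now integrate $E(w_a)-E(u)\ge0$ as in Step 2 and use \eqref{eq:step2}:
\[
0\le\frac L3\left(2q(f)+4\int du(\nabla f)\cdot\xi+\int|\nabla\xi|^2\right)+C .
\]
Letting $\epsilon\to0$ shows that the expression in parentheses is nonnegative. Taking $\xi=0$ gives $q(f)\ge0$. Replacing $\xi$ by its real multiples gives \eqref{eq:stab}.
\end{proof}

\section{Tangent map analysis}\label{sec:tangent}

\subsection{Size of the set of points that are not clean}

The first lemma is a simple case of the local structure results in \cite{HL90,Mis18}. We include a proof.

\begin{lemma}\label{lem:hedgehog}
Let $\Gamma\subset\sing u$ be a planar set. Every hedgehog point $y\in\Gamma$ is clean.
\end{lemma}

\begin{proof}
Let $P$ be the linear plane parallel to $\Gamma$ at $y$. Suppose there are points $x_i\in\sing u\setminus\Gamma$ with $x_i\to y$. Let $y_i$ be the projection of $x_i$ to $\Gamma$, and $d_i=|x_i-y_i|$. A subsequence of $u(y_i+d_i\,\cdot)$ converges to a minimizing map $v$ on $\R^n$. It is singular on $P$ and at a unit vector orthogonal to $P$.

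For every $R$ and every small $r$, monotonicity gives
\[
\Theta_v(0,R)\le\lim_{i\to\infty}\Theta_u(y_i,r)=\Theta_u(y,r).
\]
Hence $\Theta_v(0,R)\le\Theta_0$. The limit of $\Theta_v(x,R)$ as $R\to\infty$ does not depend on $x$, so $\Theta_v(x,R)\le\Theta_0$ for all $x$ and $R$. Almost every point of $P$ is a hedgehog point of $v$, and by (F1) the map $v$ is homogeneous about each of these. Thus $v$ is homogeneous and invariant along $P$. By (F5), $\sing v=P$, a contradiction.

So $\sing u=\Gamma$ near $y$. The hedgehog tangent to $u$ at $y$ is singular on $P$, so its axis is $P$. By the smooth convergence in (F2), $u$ has degree $\pm1$ on some small normal sphere centered at $y$. The other nearby normal spheres are homotopic to this one in the regular set.
\end{proof}

The next lemma, and later the critical case, use the familiar principle that a null sequence for a stability inequality forces a differential equation; compare \cite{FCS80,Mic84}. Fix logarithmic cutoffs $\eta_i\in C_c^\infty(0,\infty)$ with
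\begin{equation}\label{eq:log}
0\le\eta_i\le1,\qquad \eta_i=1\text{ on }[1/i,i],\qquad \int_0^\infty\eta_i'(R)^2R\,dR\to0 .
\end{equation}

\begin{lemma}\label{lem:four}
Let $u:\R^4\to\Sp^2$ be homogeneous and minimizing. If $\sing u$ contains a line $P$ through the origin, then $u$ is a hedgehog.
\end{lemma}

\begin{proof}
By (F3), (F5) and Lemma \ref{lem:hedgehog}, every point of $\Gamma=P\setminus\{0\}$ is clean. Write $x=(y,z)\in P\times P^\perp$ and take $f_i=\eta_i(|x|)/|z|$ in $U=\R^4\setminus\{0\}$. By \eqref{eq:q2}, with $\delta$ large,
\[
q(f_i)=\int_{\R^4}\frac{\eta_i'(|x|)^2}{|z|^2}=C\int_0^\infty\eta_i'(R)^2R\,dR\to0 .
\]
Proposition \ref{prop:clean} gives $du(\nabla|z|^{-1})=0$ on the regular set, that is, $z\cdot\nabla_zu=0$. By homogeneity, $y\,\partial_yu=0$. So $u$ is invariant along $P$, and (F5) applies.
\end{proof}

\begin{lemma}\label{lem:bad}
Let $\Gamma\subset\sing u$ be a planar set, and let $Z$ be the set of its points that are not clean. Then $Z\subset\mathcal S^{n-5}$. In particular, $Z=\emptyset$ for $n\le4$, and $\mH^{n-4}(Z)=0$ for $n\ge5$.
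\end{lemma}

\begin{proof}
Let $y\in\Gamma\setminus\mathcal S^{n-5}$, and let $P$ be the linear plane parallel to $\Gamma$ at $y$. Some tangent map $v$ at $y$ is invariant along a subspace $V$ with $\dim V\ge n-4$. Its singular set contains $P+V$, so $V\subset P$ by (F4). If $V=P$, then $v$ is a hedgehog by (F5). Otherwise $\dim V=n-4$, and the restriction of $v$ to $V^\perp$ is singular along a line. Then $v$ is a hedgehog by Lemma \ref{lem:four}. In both cases $y$ is clean by Lemma \ref{lem:hedgehog}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
For $n\le4$ this follows from Lemma \ref{lem:bad} and Proposition \ref{prop:clean}. For $n\ge5$ we cut off $Z$ by the covering argument used for stable hypersurfaces in \cite{SS81} and \cite[Section 3]{HLW24}.

Let $f=h/\rho$, and fix $\delta$ as in \eqref{eq:q2}, with $\rho>\delta$ on $\spt\xi$. Given $\sigma>0$, cover the compact set $Z\cap\spt h$ by finitely many balls $B_{r_j}(y_j)$ centered on it, with $r_j<\delta/4$ and $\sum_jr_j^{n-4}<\sigma$. Let $\zeta_j$ be a Lipschitz function with values in $[0,1]$ which vanishes on $B_{r_j}(y_j)$, equals $1$ outside $B_{2r_j}(y_j)$, and satisfies $|\nabla\zeta_j|\le1/r_j$. Put $\zeta=\min_j\zeta_j$. Since $\int_{B_{2r_j}(y_j)}\rho^{-2}\le Cr_j^{n-2}$, we have
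\[
\int\rho^{-2}|\nabla(h-\zeta h)|^2\le C\sum_jr_j^{n-4}\le C\sigma .
\]
Also $\zeta f=f$ on $\{\rho\ge\delta\}$. Hence $q(\zeta f)\to q(f)$ as $\sigma\to0$. It remains to apply Proposition \ref{prop:clean} to $\zeta f$ and the planar set $\Gamma\setminus Z$ in $U\setminus Z$.
\end{proof}

\subsection{Parallel planes}

Let $G(x,p)=|x-p|^{-1}-H(x,p)$ be the Dirichlet Green function of the ball $B_r\subset\R^3$, extended by zero. Then
\[
H(p,p)=\frac r{r^2-|p|^2},\qquad G(p,0)=\frac1{|p|}-\frac1r .
\]
Let $\Gamma=\{0,p\}$ with $0<|p|<r$. For $c_1,c_2\ge0$, the function $f_0=c_1G(\cdot,0)+c_2G(\cdot,p)$ is admissible in any open set containing $\overline{B_r}$. Near each pole, $f_0=c/\rho+b+O(\rho)$ for constants $c$ and $b$. By Green's identity, that pole contributes
\[
4\pi c\Big(\frac c\sigma+b\Big)-4\pi\sigma\Big(\frac c\sigma+b\Big)^2+o(1)=-4\pi cb+o(1)
\]
to \eqref{eq:q}. Therefore
\begin{equation}\label{eq:two}
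\frac{q(f_0)}{4\pi}=\frac{c_1^2}r+\frac{c_2^2\,r}{r^2-|p|^2}-2c_1c_2\Big(\frac1{|p|}-\frac1r\Big).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:sep}]
By Theorem \ref{thm:stab}, the form \eqref{eq:two} is nonnegative for $c_1,c_2\ge0$ and $|p|<r<1$. Let $r\to1$ and take the discriminant. The left side of the resulting inequality decreases in $|p|$ and the right side increases. The inequality fails at $|p|=0.46$.
\end{proof}

\begin{proposition}\label{prop:parallel}
The singular set of a minimizing map $u:\R^n\to\Sp^2$ does not contain two distinct parallel $(n-3)$-planes.
\end{proposition}

\begin{proof}
Suppose it contains $\R^{n-3}\times\{0,p\}$. Take $c_1=c_2=1$ and $r$ so large that $q(f_0)<0$. If $n=3$, this contradicts Theorem \ref{thm:stab}. Otherwise let $f(y,z)=\chi(y/R)f_0(z)$, where $0\le\chi\in C_c^\infty(\R^{n-3})$ is not identically zero. Then
\[
q(f)=R^{n-3}\left(q(f_0)\int\chi^2+R^{-2}\int|\nabla\chi|^2\int f_0^2\right),
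\]
which is negative for large $R$. This again contradicts Theorem \ref{thm:stab}.
\end{proof}

\subsection{Planes meeting at one point}\label{sub:meeting}

Let $n=5$ or $6$, and let $P_1,P_2\subset\R^n$ be linear $(n-3)$-planes with $P_1\cap P_2=\{0\}$. They need not be orthogonal. The set $\Gamma=(P_1\cup P_2)\setminus\{0\}$ is planar in $U=\R^n\setminus\{0\}$.

The space $N_0=P_1^\perp\cap P_2^\perp$ has dimension $6-n$. Write $P_i^\perp=N_0\oplus N_i$ orthogonally, and let $z,x_1,x_2$ be the orthogonal projections of $x$ to $N_0,N_1,N_2$. The map $x\mapsto(z,x_1,x_2)$ is a linear isomorphism onto $\R^{6-n}\times\R^{n-3}\times\R^{n-3}$. So $dx=J\,dz\,dx_1\,dx_2$ for a constant $J>0$. Set
\[
\rho_i^2=\dist(x,P_i)^2=|z|^2+|x_i|^2,\qquad R^2=|z|^2+|x_1|^2+|x_2|^2,\qquad F=\frac1{\rho_1\rho_2}.
\]
Finally let
\[
I_0=\int_{\{R=1\}}F^2,\qquad I_1=2\int_{\{R=1\}}|z|^2F^4,
\]
where $\{R=1\}$ carries the round measure in the coordinates $(z,x_1,x_2)$. Both integrals are finite.

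\begin{lemma}\label{lem:product}
For $0\le\eta\in C_c^\infty(0,\infty)$, the function $\eta(R)F$ is admissible and
\begin{equation}\label{eq:product}
q\big(\eta(R)F\big)=J\int_0^\infty\Big(I_0\,\eta'(R)^2-I_1\frac{\eta(R)^2}{R^2}\Big)R^{n-5}\,dR .
\end{equation}
\end{lemma}

\begin{proof}
Admissibility holds because $\rho F=1/\max\{\rho_1,\rho_2\}$. Integration by parts gives
\[
\int_{\{\rho>\sigma\}}|\nabla(\eta F)|^2=\int_{\{\rho>\sigma\}}\big(F^2|\nabla\eta|^2-\eta^2F\Delta F\big)-\int_{\{\rho=\sigma\}}\eta^2F\,\partial_\rho F .
\]
On $\{\rho_1=\sigma\}$ we have
\[
-F\,\partial_\rho F=\frac{F^2}\sigma+\frac1{\sigma^2\rho_2^2}\,\nabla\rho_1\cdot\nabla\log\rho_2 .
\]
The first term cancels the boundary term in \eqref{eq:q}. The second contributes $o(1)$, since $\eta^2\rho_2^{-2}\nabla\log\rho_2$ is continuous near $P_1$ and $\nabla\rho_1$ has mean zero on each normal sphere. The same holds near $P_2$.

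In the Euclidean metric of $\R^n$, we have $\nabla\rho_i=(z+x_i)/\rho_i$ and $\nabla R=(z+x_1+x_2)/R$, and each $1/\rho_i$ is harmonic. Hence
\begin{equation}\label{eq:laplace}
\Delta F=2F^3\big(|z|^2+x_1\cdot x_2\big),\qquad |\nabla R|^2=1+\frac{2\,x_1\cdot x_2}{R^2}.
\end{equation}
The involution $(z,x_1,x_2)\mapsto(z,-x_1,x_2)$ preserves $\rho_1$, $\rho_2$, $R$ and the Lebesgue measure. So the terms containing $x_1\cdot x_2$ integrate to zero over $\{\rho>\sigma\}$. Letting $\sigma\to0$, we get
\[
q(\eta F)=\int_{\R^n}F^2\eta'(R)^2-2\eta(R)^2|z|^2F^4 .
\]
This is \eqref{eq:product} in polar coordinates.
\end{proof}

\begin{proposition}\label{prop:five}
The singular set of a minimizing map $u:\R^5\to\Sp^2$ does not contain two $2$-planes meeting only at the origin.
\end{proposition}

\begin{proof}
The best constant in Hardy's inequality on the half-line is $\frac14$. By \eqref{eq:product} and Theorem \ref{thm:stab}, it therefore suffices to prove $I_1>I_0/4$.

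On $\Sp^4\subset\R\times\R^2\times\R^2$, the coordinate $z$ has density proportional to $1-z^2$. For fixed $z$, the variable $|x_1|^2$ is uniformly distributed on $[0,1-z^2]$. Hence the pair $(t,s)=(|z|,\rho_1^2)$ has a constant density $\kappa>0$ on $\{0<t<1,\ t^2<s<1\}$. Moreover $\rho_2^2=1+t^2-s\le1$. Consequently,
\begin{align*}
I_0&=\kappa\int_0^1\!\!\int_{t^2}^1\frac{ds\,dt}{s(1+t^2-s)}=\kappa\int_0^1\frac{4\log(1/t)}{1+t^2}\,dt<4\kappa,\\
I_1&\ge\kappa\int_0^1\!\!\int_{t^2}^1\frac{2t^2}{s^2}\,ds\,dt=\frac43\kappa .
\end{align*}
Thus $I_1>I_0/3$.
\end{proof}

For $n=6$ we have $I_1=0$, and these test functions no longer make $q$ negative. We prove the following in Section \ref{sec:critical}.

\begin{proposition}\label{prop:six}
The singular set of a homogeneous minimizing map $u:\R^6\to\Sp^2$ does not contain two $3$-planes meeting only at the origin.
\end{proposition}

\subsection{Proof of Theorems \ref{thm:planes} and \ref{thm:main}}

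\begin{proof}[Proof of Theorem \ref{thm:planes}]
Suppose $\sing u$ contains two distinct affine $(n-3)$-planes. By Proposition \ref{prop:parallel}, the linear planes $P_1,P_2$ parallel to them are distinct. By Lemma \ref{lem:bound}, (F1) and (F2), the maps $u(R\,\cdot)$ converge along a sequence $R\to\infty$ to a homogeneous minimizing map $v$. It is singular on $P_1\cup P_2$.

If $P_1\cap P_2$ contains a vector $e\ne0$, take a tangent map of $v$ at $e$. It is singular on $P_1\cup P_2$ and invariant along $\R e$. Its restriction to $e^\perp$ is again a homogeneous minimizing map which is singular on two distinct planes of codimension three.

Repeating this step, we may assume $P_1\cap P_2=\{0\}$. Then $2(n-3)\le n$, and $n\ge4$ since $P_1\ne P_2$. The cases $n=4,5,6$ are excluded by Lemma \ref{lem:four}, Proposition \ref{prop:five} and Proposition \ref{prop:six}, respectively.
\end{proof}

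\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that for every $i\geq2$ there is a counterexample $u_i,\Gamma_1^i,\Gamma_2^i,x_0^i$ with $\varepsilon=i^{-2}$. Let $r_i$ be a radius for which both sheets satisfy the flatness condition. After exchanging the sheets if necessary, we can choose $x_i\in\Gamma_1^i\setminus\Gamma_2^i$ with $|x_i-x_0^i|<r_i/(2i)$. Let $x_i'$ be a point of $\Gamma_2^i$ nearest to $x_i$, and put $d_i=|x_i-x_i'|$. Then $0<d_i<r_i/(2i)$.

Apply the flatness condition at scale $id_i$, to $\Gamma_1^i$ at $x_i$ and to $\Gamma_2^i$ at $x_i'$. Along a subsequence, the sets $(\Gamma_1^i-x_i)/d_i$ and $(\Gamma_2^i-x_i)/d_i$ converge locally to affine $(n-3)$-planes $P_1$ and $P_2$. We have $0\in P_1$ and $\dist(0,P_2)=1$.

By Lemma \ref{lem:bound} and (F2), a further subsequence of $u_i(x_i+d_i\,\cdot)$ converges to a minimizing map on $\R^n$ which is singular on $P_1\cup P_2$. This contradicts Theorem \ref{thm:planes}.
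\end{proof}

\section{Critical case for $n=6$}\label{sec:critical}

\begin{proof}[Proof of Proposition \ref{prop:six}]
Suppose $P_1\cup P_2\subset\sing u$. We use the notation of Subsection \ref{sub:meeting}, where now $N_0=\{0\}$. Let $f_i=\eta_i(R)F$ with $\eta_i$ as in \eqref{eq:log}. By \eqref{eq:product},
\begin{equation}\label{eq:null}
q(f_i)\to0 .
\end{equation}

We first show that the planes are orthogonal. Let $\psi\in C_c^\infty(\R^6\setminus(P_1\cup P_2))$. For small $|t|$ and all large $i$, the function $f_i+t\psi$ is admissible and $f_i=F$ near $\spt\psi$. Theorem \ref{thm:stab} and \eqref{eq:null} give
\[
2t\int\nabla F\cdot\nabla\psi+t^2\int|\nabla\psi|^2\ge0 .
\]
Hence $F$ is harmonic off the planes. By \eqref{eq:laplace}, $x_1\cdot x_2=0$ for all $x_1\in N_1$ and $x_2\in N_2$. So $\R^6=N_1\oplus N_2$ is an orthogonal sum, and $P_j=\{x_j=0\}$.

Next, \eqref{eq:stab} and \eqref{eq:null} give $du(\nabla F)=0$ on the regular set. Together with homogeneity, this says
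\[
\frac{x_1\cdot\nabla_{x_1}u}{|x_1|^2}+\frac{x_2\cdot\nabla_{x_2}u}{|x_2|^2}=0,\qquad x_1\cdot\nabla_{x_1}u+x_2\cdot\nabla_{x_2}u=0 .
\]
The two equations are independent where $|x_1|\ne|x_2|$. So both radial derivatives vanish almost everywhere, and
\[
u(x_1,x_2)=\Phi\Big(\frac{x_1}{|x_1|},\frac{x_2}{|x_2|}\Big)
\]
for a map $\Phi:\Sp^2\times\Sp^2\to\Sp^2$.

By Lemma \ref{lem:bad}, the point $(0,\omega_2)\in P_1$ is clean for almost every $\omega_2\in\Sp^2$. For such $\omega_2$, the map $\Phi$ is smooth near $\Sp^2\times\{\omega_2\}$. The tangent map of $u$ at $(0,\omega_2)$ is therefore
\[
(x_1,x_2)\mapsto\Phi\big(x_1/|x_1|,\omega_2\big).
\]
By (F5) it is a hedgehog. Thus $\Phi(\cdot,\omega_2)$ is the restriction of a linear map for almost every $\omega_2$. By symmetry, the same is true of $\Phi(\omega_1,\cdot)$ for almost every $\omega_1$. The first property gives
\[
\Phi(\omega_1,\omega_2)=\sum_{j=1}^3\omega_1^j\,\Phi_j(\omega_2),\qquad \Phi_j(\omega_2)=3\fint_{\Sp^2}\omega^j\,\Phi(\omega,\omega_2)\,d\omega ,
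\]
almost everywhere. The second shows that each $\Phi_j$ agrees almost everywhere with a linear map.

Hence $\Phi$ agrees almost everywhere with a bilinear map $b:\R^3\times\R^3\to\R^3$, and $|b|=1$ on $\Sp^2\times\Sp^2$ by continuity. The function $\omega_2\mapsto\det b(\cdot,\omega_2)$ is then continuous and nowhere zero on $\Sp^2$. It is also odd, being a homogeneous cubic polynomial. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
The map $x/|x|$ from $\R^{k+1}$ to $\Sp^k$ is minimizing \cite{Lin87}. Since $|xy|=|x||y|$, each slice $u(\cdot,y)$ with $y\ne0$ is the composition of this map with an orthogonal transformation. So is each slice $u(x,\cdot)$ with $x\ne0$. In particular, $|\nabla u|^2=k|x|^{-2}+k|y|^{-2}$ is locally integrable, and $\sing u=\{x=0\}\cup\{y=0\}$.

Let $v\in W^{1,2}_{\mathrm{loc}}(\R^{2k+2},\Sp^k)$ agree with $u$ outside a compact subset of $B_R\times B_R$. Almost every slice of $v$ is a competitor for the corresponding slice of $u$. Therefore
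\[
\int_{B_R\times B_R}|\nabla_xu|^2\le\int_{B_R\times B_R}|\nabla_xv|^2,\qquad
\int_{B_R\times B_R}|\nabla_yu|^2\le\int_{B_R\times B_R}|\nabla_yv|^2 .
\]
Adding these inequalities shows that $u$ is minimizing.
\end{proof}

\end{document}
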